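# A simple nuclear C\*-algebra with no Cartan subalgebra and no groupoid model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a unital simple separable AH algebra with a unique tracial state that has no Cartan subalgebra and is not the C\*-algebra of any twisted étale groupoid. The groupoid may be non-Hausdorff, and the completion may be full, reduced, exotic or essential. The conclusions persist after stabilization.

## 1. Introduction

By Renault's theorem [Re], a separable C\*-algebra with a Cartan subalgebra is the reduced C\*-algebra of a twisted étale groupoid. We answer two existence questions in the negative.

1. Is every separable C\*-algebra the reduced C\*-algebra of a twisted groupoid? This is Question (5) of Buss, Garcia and Pacheco [BGP1, §6].
2. Does every simple separable nuclear C\*-algebra have a Cartan subalgebra? By Barlak and Li [BL], a positive answer would have solved the UCT problem.

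**Previous results.** Li [Li] found Cartan subalgebras in all classifiable simple C\*-algebras. Ivanov and Raad, together with work of Evington and Sibbel, obtained untwisted principal models for all of them (see [IR]). Cartan subalgebras also exist in the standard non-classifiable examples: Villadsen algebras, by Li and Raad [LRa], and Rørdam's finite–infinite algebra, by Keuppens and Martínez [KM].

The strongest negative results known to me are the following.

- Li and Renault [LRe] showed that $C_r^*(F_n)$ and certain homogeneous algebras have no Cartan subalgebra. The former are non-nuclear and are themselves groupoid algebras. The latter are not simple, and are Morita equivalent to twisted groupoid algebras [RT].
- Buss and Sims [BS] showed that an algebra not isomorphic to its opposite has no *untwisted* model.
- Buss, Garcia and Pacheco [BGP1, BGP2] excluded twisted models for $B(H)$ and the Calkin algebra, and reduced Hausdorff twisted models for all non-subhomogeneous von Neumann algebras. These algebras are non-separable and non-nuclear.

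**New results.** Call an operator on $\ell^2(I)$ *monomial* if its matrix has at most one nonzero entry in each row and each column. These operators form a \*-semigroup. Call a C\*-algebra *monomial* if, in some faithful representation, it is generated by monomial operators. It is then their closed linear span.

**Theorem A.** *There is a unital simple separable AH algebra $B$ with a unique tracial state such that no C\*-algebra Morita equivalent to $B$ is monomial.*

**Corollary B.** *Let $A$ be a separable C\*-algebra Morita equivalent to $B$, for example $B$ or $B\otimes\mathcal K$.*

1. *$A$ is not the full, reduced, exotic or essential C\*-algebra, in the sense of [EP], of any twisted étale groupoid with locally compact Hausdorff unit space. The groupoid need not be Hausdorff.*
2. *If $D\subset A$ is a regular abelian subalgebra, then no character of $D$ extends uniquely to a state of $A$. In particular, $A$ has no regular masa, and hence no Cartan subalgebra.*
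3. *If $A$ is unital, it is not the full or reduced twisted C\*-algebra of any locally compact Hausdorff groupoid with a continuous Haar system of full support.*

Being AH, the algebra $B$ is nuclear and satisfies the UCT. The UCT problem itself is therefore not decided here.

**Method.** Our starting point is the idea of Exel and Pitts [EP] that a regular inclusion can be analysed without a conditional expectation or a Hausdorff hypothesis, by localizing at characters of the abelian algebra. Normalizers move the characters, the remaining information lies in the isotropy, and at a character with a unique state extension the local modules are one-dimensional.

We use this idea twice. In §2 it produces monomial representations. In §§3–4 it shows that monomial generators of an exact algebra have virtually abelian isotropy in every finite-dimensional representation. We call such families of matrices *tame*.

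The algebra $B$ is a variant of Villadsen's algebras of the second type [Vi], which were recently used for the generator problem [Gen]. We replace his line bundles by tautological bundles over very large Grassmannians. Finitely many monomial elements then give tame families, and these pass down to earlier stages of the inductive system. There they select a bounded number of Lagrangian subspaces of a finite symplectic space. The generalized Sullivan conjecture rules out such a selection.

## 2. Theorem A implies Corollary B

The algebra $A$ is simple, so all its nonzero representations are faithful.

For (1), each listed completion, if nonzero, carries at least one regular representation on a source fibre. For the essential algebra, take a unit with trivial isotropy [EP, §18]. In that representation, sections supported on bisections act by monomial operators. They span a dense subspace, contradicting Theorem A.

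Part (3) follows from (1). Indeed, by [BGP2], unitality of either algebra forces the groupoid to be étale, and the Haar system may then be replaced by counting measures.

For (2), regularity means that $D$ contains an approximate unit of $A$ and that the normalizers of $D$ span a dense subspace. If $n$ is a normalizer and $\eta$ is a character with $\eta(n^*n)\neq0$, then $\eta_n(d)=\eta(n^*dn)/\eta(n^*n)$ is a character, and $(\eta_n)_{n^*}=\eta$ [EP, §4].

Suppose a character $\chi$ has a unique state extension. That state is pure, so its GNS representation $\pi$ is irreducible. Let $\mathcal H_\eta$ be the joint eigenspace of $\pi(D)$ for $\eta$. A unit vector lies in $\mathcal H_\eta$ exactly when its vector state restricts to $\eta$. All unit vectors of $\mathcal H_\chi$ therefore induce the same state, so $\dim\mathcal H_\chi=1$.

A normalizer $n$ kills $\mathcal H_\eta$ if $\eta(n^*n)=0$. Otherwise it maps $\mathcal H_\eta$ bijectively onto $\mathcal H_{\eta_n}$, with a multiple of $n^*$ as inverse. The distinct spaces $\mathcal H_{\chi_n}$ are thus orthogonal lines, and they span the Hilbert space by regularity. Every normalizer is monomial with respect to them, contradicting Theorem A.

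Finally, a regular masa in a separable C\*-algebra has a dense set of characters with unique state extension [EP, §§12 and 23]. ∎

## 3. Tame sets of matrices

Write $G^\circ$ for the identity component of a compact group $G$.

**Definition.** A set $X\subset M_r$ is *tame* if there is a compact group $G\subset U(r)$, with $G^\circ$ abelian, such that
$$X\subset\{ua: u\in G,\ a\in\operatorname{span}G^\circ\}.$$
We call $G$ a *witness*. The right-hand side is a unital \*-semigroup, so $X$ is tame if and only if the unital \*-semigroup it generates is tame.

### Localization

Let $\mathcal N\subset M_r$ be a unital \*-semigroup. Let $\mathfrak d$ be a unital commutative \*-subalgebra with $x\mathfrak dx^*\subset\mathfrak d$ for all $x\in\mathcal N$, and let $f$ be a minimal projection of $\mathfrak d$.

Since $x^*x\in\mathfrak d$, a nonzero $xf$ is a multiple of a partial isometry $v$ with $v^*v=f$. The projection $f'=vv^*$ lies in $\mathfrak d$, and it is minimal because $v^*\mathfrak dv=\mathbb Cf$. The same argument shows that the range projection of $x^*f'$ is minimal. It is not orthogonal to $f$, so it equals $f$. Hence $x^*f'=(xf)^*$.

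The nonzero partial isometries $\lambda xf$, with $\lambda\in\mathbb C$, therefore form a groupoid $\mathcal V$ whose units are the minimal projections. Let $\mathcal V_f\subset U(f\mathbb C^r)$ be its isotropy groups. Note that if $\lambda xf\in\mathcal V_f$, then $x$ commutes with $f$.

**Lemma 3.1.** *If each closure $\overline{\mathcal V_f}$ has abelian identity component, then $\mathcal N$ is tame. A witness is the closure of*
$$G=\{u\in U(r):uf\in\mathcal V\text{ for all minimal }f\}.$$

*Proof.* The group $G$ contains $\prod_f\mathcal V_f$ with finite index, so $\overline G^{\,\circ}$ is abelian. It contains $U(\mathfrak d)$, so $\mathfrak d\subset\operatorname{span}\overline G^{\,\circ}$.

For $x\in\mathcal N$, the partial bijection $f\mapsto f'$ preserves the orbits of $\mathcal V$, and so extends to a permutation preserving those orbits. Choose arrows of $\mathcal V$ for the added pairs. This gives $u\in G$ with $x=u\sum_f\|xf\|f$. ∎

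### Tameness is a polynomial condition

For an integer $e\geq1$, consider the law
$$\text{the elements }y^*x^ey\quad(x,y\in\mathcal N)\quad\text{commute pairwise.}\tag{$L_e$}$$

**Lemma 3.2.** *Let $\mathcal N\subset M_r$ be a unital \*-semigroup.*

(a) *If $\mathcal N$ is tame, it satisfies $(L_e)$ for an integer $e=e(r)$ depending only on $r$.*

(b) *If $\mathcal N$ satisfies $(L_e)$ for some $e$, it is tame. It then has a witness normalized by every unitary that normalizes $\mathcal N$.*

*Proof.* (a) By Jordan's theorem, every finite subgroup of $U(r)$ has an abelian normal subgroup of index at most some $J(r)$. Put $e=J(r)!$, so that $e$-th powers commute in every finite subgroup.

Let $G$ be a witness. It has a finite subgroup $F$ meeting every component [BoS, Lemme 5.11]. Let $G^\circ[n]$ be the $n$-torsion of the torus $G^\circ$. The finite groups $F\cdot G^\circ[n!]$ increase to a dense subgroup of $G$, so $e$-th powers commute in $G$.

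These powers generate a commutative \*-algebra $\mathfrak b$ normalized by $G$. It contains $G^\circ$, because $G^\circ$ is divisible. Writing $x,y\in\mathcal N$ in the form $ua$ now gives $x^e\in\mathfrak b$ and $y^*x^ey\in\mathfrak b$.

(b) Let $\mathfrak d$ be the unital commutative \*-algebra generated by the $y^*x^ey$. It contains every $x^e$ and every $y^*y$. If $a_1,\dots,a_n$ are among these generators and $w\in\mathcal N$, then
$$w^*a_1\cdots a_nw\,(w^*w)^{n-1}=\prod_{i=1}^n w^*a_iw\in\mathfrak d.$$
Inverting $w^*w$ on its support gives $w^*\mathfrak dw\subset\mathfrak d$.

If $v=\lambda xf\in\mathcal V_f$, then $v^e=\lambda^ex^ef\in\mathbb Cf$. Thus $\overline{\mathcal V_f}$ has finite exponent modulo scalars, and its identity component consists of scalars. Lemma 3.1 applies. The resulting witness is canonically constructed from $\mathcal N$ and $e$, which proves the last assertion. ∎

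For a projection $q\ne0$, put $T_q=\{q+t(1-q):t\in\mathbb T\}$. In the next proposition it is essential that the target space does not depend on $l$.

**Proposition 3.3.** *Let $E$ be a finite-dimensional Hilbert space. There are a finite-dimensional real representation $Q(E)$ of $U(E)$ and, for every $l$, a continuous conjugation-equivariant map*
$$\Theta:\operatorname{End}(E)^l\to Q(E)$$
*with the following property. If $x=(x_1,\dots,x_l)$ is tame and $T_q$ fixes $\Theta(x)$, then:*

(i) *the tuple $(qx_sq)_s$ is tame in $\operatorname{End}(qE)$;*

(ii) *the operators $(1-q)x_sqx_s^*(1-q)$ commute pairwise.*

*Proof.* Let $r=\dim E$. Consider the real polynomial ring in the real coordinates of countably many matrices $y_1,y_2,\dots\in\operatorname{End}(E)$. The law $(L_{e(r)})$, applied to all \*-words in these matrices, generates an ideal invariant under permutations of the matrices. By the theorem of Cohen and Hillar–Sullivant [HS, Theorem 1.1], every such invariant ideal is generated by finitely many permutation orbits.

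By Lemma 3.2, there are therefore finitely many polynomials $g_\alpha(y_1,\dots,y_k)$ such that a nonempty set $X$ is tame exactly when all the $g_\alpha$ vanish on $X^k$. Let $d$ bound their degrees.

Let $Q(E)$ be the space of quadratic forms on the real polynomials of degree at most $d$ on $\operatorname{End}(E)$. Define
$$\Theta(x)(g)=\sum_s g(x_s)^2.$$
The null space of $\Theta(x)$ consists of the polynomials vanishing at all the $x_s$. If $T_q$ fixes $\Theta(x)$, those polynomials also vanish on
$$X=\{tx_st^*:t\in T_q,\ 1\le s\le l\}.$$
Applying this to each $g_\alpha$, one variable at a time, shows that $X$ is tame.

By Lemma 3.2, $X$ has a witness $G$ normalized by $T_q$. The connected group $T_q$ acts trivially on the torus $G^\circ$. Hence the compact group $T_qG$ has abelian identity component $T_qG^\circ$, whose span contains $q$ and $1-q$. So $X\cup\{q,1-q\}$ is tame.

The unital \*-semigroup generated by this set satisfies $(L_{e(r)})$. In particular its elements $y^*y$ commute, which gives (ii). The law also holds in the \*-subsemigroup generated by $q$ and the $qx_sq$, whose unit is $q$. Lemma 3.2(b) gives (i). ∎

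## 4. Exactness forces tameness

A tracial state on a unital C\*-algebra $C\subset B(\mathcal H)$ is *amenable* if it extends to a state $\varphi$ on $B(\mathcal H)$ with $\varphi(cb)=\varphi(bc)$ for all $c\in C$ and $b\in B(\mathcal H)$. We use the following result of Kirchberg and Brown [Br, §4.3]: an amenable trace on a separable exact C\*-algebra has injective GNS von Neumann algebra.

**Proposition 4.1.** *Let $x_1,\dots,x_l$ be monomial operators on $\ell^2(I)$ generating an exact C\*-algebra $C$. For every \*-homomorphism $\pi:C\to M_r$, the tuple $(\pi(x_s))_s$ is tame.*

*Proof.* Add a point to $I$ at which all the $x_s$ vanish. We may then adjoin the identity to $C$ and extend $\pi$ unitally. Let $\mathcal N$ be the unital \*-semigroup generated by the $x_s$. Its image normalizes $\mathfrak d=\pi(C\cap\ell^\infty(I))$. In view of Lemma 3.1, suppose that some $\overline{\mathcal V_f}$ has non-abelian identity component. We derive a contradiction.

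*A free subgroup.* A solvable compact connected Lie group is abelian, so $\mathcal V_f$ is not virtually solvable. By the Tits alternative [Ti], it contains a non-abelian free group $F$ of finite rank. After passing to a finite-index subgroup, $\overline F$ is connected.

Decompose $f\mathbb C^r$ into irreducible $F$-subspaces. For each summand, the elements acting on it as scalars form a normal subgroup of $F$. The intersection of these subgroups is central, hence trivial. Finitely many nontrivial normal subgroups of a non-abelian free group have nontrivial intersection. Thus there is an irreducible summand $E$ on which no nontrivial element of $F$ is scalar. From now on, regard $F$ as a subgroup of $U(E)$.

Choose $y_1,\dots,y_k\in\mathbb C\mathcal N$ such that $E$ reduces each $\pi(y_i)$ and the restrictions freely generate $F$. Put $C_0=C^*(1,y_1,\dots,y_k)$. By Arveson's theorem, the representation of $C_0$ on $E$ extends to a unital completely positive map
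$$\Psi:B(\ell^2(I))\to\operatorname{End}(E),$$
with $C_0$ in its multiplicative domain. Let $\mathbb E$ be the expectation onto $\ell^\infty(I)$, and put $\varphi=\operatorname{tr}\circ\Psi\circ\mathbb E$, where the trace is normalized.

*An amenable trace.* Let $y$ be a word in the $y_i$ and $y_i^*$, and put $v=\Psi(y)\in F$. Since $y$ is monomial, $\mathbb E(yby^*)=y\mathbb E(b)y^*$, so $\varphi(yby^*)=\varphi(b)$. Since $yy^*$ is diagonal and $\Psi(yy^*)=1$, we also have $\varphi(byy^*)=\varphi(b)$. Hence
$$\varphi(by)=\varphi(ybyy^*)=\varphi(yb).$$
Thus $\tau=\varphi|_{C_0}$ is an amenable trace, and the $y_i$ become unitaries in its GNS representation.

*We claim that $\tau(y)=0$ whenever $v\ne1$.* Identify $\ell^\infty(I)$ with $C(\beta I)$, and let $\mu$ be the measure representing $\varphi$ there. The Radon–Nikodym theorem gives
$$\Psi(d)=\int d\cdot\rho\;d\mu\qquad(d\in C(\beta I)),$$
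where $\rho$ takes values in the positive matrices of normalized trace one.

The partial bijection of $I$ underlying $y$ extends to a homeomorphism $\sigma$ between clopen subsets of $\beta I$. Both $y^*y$ and $yy^*$ equal $1$ almost everywhere, so these subsets are conull, and $ydy^*=d\circ\sigma^{-1}$ almost everywhere. The identity $\Psi(ydy^*)=v\Psi(d)v^*$ now shows that $\sigma$ preserves $\mu$ and that $\rho\circ\sigma=v\rho v^*$ almost everywhere. The distribution $\rho_*\mu$ is therefore invariant under conjugation by $F$, and hence by $\overline F$.

Let $\chi\in\ell^\infty(I)$ be the indicator of the points of $I$ fixed by $\sigma$. Then $\mathbb E(y)=y\chi$. Thus $v\Psi(\chi d)=\Psi(\mathbb E(y)d)$ for all diagonal $d$, and so
$$\chi\,v\rho=\mathbb E(y)\rho\quad\text{almost everywhere.}$$
Almost everywhere on $\{\chi=1\}$, the range of $\rho$ therefore lies in an eigenspace of $v$.

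Fix $0\ne\xi\in E$. The set of $g\in\overline F$ for which $g\xi$ is an eigenvector of $v$ is real analytic. If it were all of $\overline F$, the connected orbit of $\xi$ would lie in one eigenspace, and irreducibility would make $v$ scalar. So this set is Haar null. By invariance of $\rho_*\mu$ and Fubini's theorem, the range of $\rho$ almost never lies in an eigenspace of $v$. Hence $\chi=0$ almost everywhere, and $\tau(y)=0$.

By the claim, the GNS von Neumann algebra of $\tau$ contains the free group factor $L(F)$. But $C_0$ is exact, so this finite von Neumann algebra is injective, and so are its von Neumann subalgebras. This is a contradiction. ∎

## 5. The topological obstruction

Fix a prime $p$, and write $\widehat K$ for the Bousfield–Kan $\mathbb F_p$-completion of a space $K$ [BK]. As usual, we pass freely between spaces and their singular complexes. We use three published facts.

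- **(T1)** The natural map $K\to\widehat K$ is a mod $p$ homology isomorphism if $K$ is simply connected [BK].
- **(T2)** If $K$ is a connected finite complex, then $\widehat K$ is naturally the homotopy limit of a tower of connected spaces $K_s$ whose homotopy groups are finite and vanish above degree $s$. Take for $K_s$ the $s$-th Postnikov section of the $s$-th stage of the Bousfield–Kan tower [BK].
- **(T3)** If a finite $p$-group $P$ acts on a finite $P$-CW complex $K$, the natural map $\widehat{K^P}\to\widehat K^{hP}=\operatorname{Map}_P(EP,\widehat K)$ is a weak equivalence. This is the generalized Sullivan conjecture, proved by Carlsson, Lannes and Miller [Ca, La, DMN].

**Lemma 5.1.** *Let $\Gamma$ be a finite group, $K$ a connected finite $\Gamma$-complex, and $C$ a free $\Gamma$-complex with finite skeleta. If every skeleton of $C$ admits a $\Gamma$-map to $\widehat K$, then so does $C$.*

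*Proof.* By obstruction theory, each set $\pi_0\operatorname{Map}_\Gamma(C,K_s)$ is finite. It is nonempty because a map on the $(s+1)$-skeleton extends over $C$. The inverse limit of these sets is therefore nonempty. Hence so is
$$\operatorname{holim}_s\operatorname{Map}_\Gamma(C,K_s)\simeq\operatorname{Map}_\Gamma(C,\widehat K).\qquad∎$$

Write $S(R)$ for the unit sphere of a finite-dimensional orthogonal representation $R$, and $*$ for the join.

**Lemma 5.2.** *Let $\Gamma$ be finite, $Z$ a finite free $\Gamma$-complex, and $K$ a connected finite $\Gamma$-complex. Suppose there is no $\Gamma$-map $Z\to\widehat K$. Let $P$ be a finite $p$-group and $R$ a representation of $\Gamma\times P$ with $R^P=0$. Put $K'=K*S(R)$, with $P$ acting trivially on $K$.*

*Then there is $N$ such that, for every $N$-connected $P$-space $Z'$, there is no $(\Gamma\times P)$-map $Z\times Z'\to\widehat{K'}$.*

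*Proof.* The $N$-skeleton of $EP$ maps equivariantly to every $N$-connected $P$-space. If the conclusion fails, Lemma 5.1 therefore gives an equivariant map $Z\times EP\to\widehat{K'}$. Its adjoint is a $\Gamma$-map $Z\to\widehat{K'}^{\,hP}$.

Since $(K')^P=K$, (T3) gives a $\Gamma$-equivariant weak equivalence $\widehat K\to\widehat{K'}^{\,hP}$. As $Z$ is free, the map from $Z$ lifts up to equivariant homotopy to $\widehat K$. This is a contradiction. ∎

### The symplectic data

Let $\kappa\ge3$ be an integer and $p>\kappa$ a prime. Give $V=\mathbb F_p^{2\kappa}$ a symplectic form $\omega$, with symplectic basis $a_1,b_1,\dots,a_\kappa,b_\kappa$.

The Heisenberg–Weil representation [Ge] on $W=\mathbb C^{p^\kappa}$ consists of Weyl unitaries $w(v)$, for $v\in V$, and a unitary representation of $\operatorname{Sp}(V)$. With $\zeta=e^{2\pi i/p}$ and exponents in $\mathbb F_p$, they satisfy
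$$w(v)w(v')=\zeta^{\omega(v,v')/2}w(v+v'),\qquad g\,w(v)\,g^{-1}=w(gv).$$

Choose a nontrivial finite $p$-subgroup of the scalar unitaries. Let $P$ be the $p$-group generated by it and the Weyl unitaries. Put
$$\Gamma=P\cdot\operatorname{Sp}(V)\subset U(W).$$
Then $\Gamma/P=\operatorname{Sp}(V)$.

Let $\Delta$ be the space of probability vectors on the set of Lagrangian subspaces of $V$ that have at most $\kappa$ nonzero entries. This is the $(\kappa-1)$-skeleton of a simplex, and $\Gamma$ acts on it through $\operatorname{Sp}(V)$.

**Proposition 5.3.** *Let $R$ be a representation of $\Gamma$ with $R^P=0$, and put $K=\Delta*S(R)$. There is $N$ such that no $N$-connected $\Gamma$-space admits a $\Gamma$-map to $\widehat K$.*

*Proof.* Otherwise Lemma 5.1 gives a $\Gamma$-fixed point of $M=\operatorname{Map}(E\Gamma,\widehat K)$. We exclude this by a degree argument in the style of Lebesgue's covering theorem.

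For a face $F$ of $[0,1]^\kappa$, including the cube itself, put
$$\sigma(F)=\{a_i:t_i=0\text{ on }F\}\cup\{b_i:t_i=1\text{ on }F\}.$$
These vectors are pairwise orthogonal, so the transvections $x\mapsto x+\omega(x,v)v$, for $v\in\sigma(F)$, commute. Together with $P$ they generate a $p$-group $P_F$. If $F'\subset F$, then $P_{F'}\supset P_F$.

A Lagrangian is invariant under the transvection along $v$ exactly when it contains $v$. Also, a $p$-group acts trivially on any set of at most $\kappa<p$ elements. Therefore $K^{P_F}=\Delta^{P_F}$ is the $(\kappa-1)$-skeleton of the nonempty simplex on the Lagrangians containing $\sigma(F)$. It is simply connected because $\kappa\ge3$.

By (T1) and (T3), the natural maps $\Delta^{P_F}\to M^{P_F}$ are mod $p$ homology isomorphisms. They are compatible with inclusions of faces.

Take all chains with coefficients in $\mathbb F_p$. Sending each vertex to the fixed point of $M$, and each higher cell to zero, defines compatible augmentation-preserving chain maps
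$$C_*^{\rm cell}(F)\to C_*(M^{P_F}).$$
The cellular complexes form a free diagram, with one generator for each face. By induction on the dimension of the face, these maps lift along the homology isomorphisms, up to compatible chain homotopy. We obtain compatible augmentation-preserving chain maps
$$c:C_*^{\rm cell}(F)\to C_*(\Delta^{P_F}).$$

Define $g:\Delta\to[0,1]^\kappa$ to be affine on simplices, with $g_i(L)=0$ if $a_i\in L$ and $g_i(L)=1$ otherwise. A Lagrangian containing $b_i$ cannot contain $a_i$. Hence $g(\Delta^{P_F})\subset F$.

By induction on $\dim F$, the chain $g_\#c(F)$ represents the fundamental class of $(F,\partial F)$. For the whole cube this is impossible, because $g(\Delta)$ has dimension at most $\kappa-1$ and so misses an interior point. ∎

## 6. Construction of $B$

### Fibres

Start with $E_0=\mathbb C^3$. Given $E_{m-1}$ of dimension $r_{m-1}$, put $\kappa_m=mr_{m-1}$ and choose a prime $p_m>\kappa_m$. Let $V_m,W_m,\Delta_m$ be the corresponding symplectic data, and set
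$$E_m=E_{m-1}\oplus(\mathbb C^{r_{m-1}}\otimes W_m).$$
Let $E_\infty$ be the Hilbert completion of $\bigcup_mE_m$. The group $U(W_m)$ acts on the $m$-th new summand through $W_m$, and trivially on all other summands. Write $T_m$ for its centre.

### Test representations

For $1\le m\le i$, let $R_{m,i}$ be the invariant complement of the $T_i$-fixed vectors in
$$\operatorname{End}(\mathbb C^m\otimes E_i)^{\oplus i}\ \oplus\ Q(\mathbb C^m\otimes E_i).$$
This is a representation of $U(W_1)\times\dots\times U(W_i)$. The circle $T_i$ has finitely many weights on it, all nonzero. Choose a nontrivial finite $p_m$-subgroup $C_{m,i}\subset T_i$ with no nonzero fixed vector in $R_{m,i}$.

Let $\Gamma_m\subset U(W_m)$ be the group of §5 formed with the scalars $C_{m,m}$. Let $R'_m$ be the invariant complement of the vectors fixed by the Weyl unitaries in $\operatorname{End}(\mathbb C^{\kappa_m}\otimes W_m)^{\otimes2}$. For $m\le n$, put
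$$\Gamma_{m,n}=\Gamma_m\times C_{m,m+1}\times\dots\times C_{m,n},$$
$$K_{m,n}=\Delta_m*S(R'_m\oplus R_{m,m}\oplus\dots\oplus R_{m,n}).$$

### Base spaces

Let $Z_n$ be the Stiefel manifold of linear isometries $W_n\to\mathbb C^{N_n}$. It is a closed, $2(N_n-\dim W_n)$-connected manifold on which $U(W_n)$ acts freely. We choose the integers $N_n$ so that

> **(∗)** For all $m\le n$, there is no $\Gamma_{m,n}$-map from $Z_m\times\dots\times Z_n$ to the $p_m$-completion of $K_{m,n}$. In particular, there is none to $K_{m,n}$.

This is done by induction on $n$. The groups and targets above do not depend on the $N_i$. For $m=n$, Proposition 5.3 gives (∗) for all large $N_n$. For $m<n$, Lemma 5.2 does so, since $K_{m,n}=K_{m,n-1}*S(R_{m,n})$. Only finitely many conditions are imposed on each $N_n$.

### The inductive limit

Put $Z=\prod_{n\ge1}Z_n$, and choose a sequence $(y^{(m)})$ in $Z$ all of whose tails are dense. Let $B_0=\operatorname{End}(E_0)$. For $m\geq1$, let $B_m$ be the algebra of continuous, $\prod_{i\le m}U(W_i)$-equivariant functions
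$$Z_1\times\dots\times Z_m\to\operatorname{End}(E_m).$$
It is the endomorphism algebra of a vector bundle over a product of Grassmannians. We regard its elements as functions on $Z$.

Define unital embeddings $\phi_m:B_{m-1}\to B_m$ by
$$\phi_m(b)(z)=b(z)\oplus\bigl(b(y^{(m)})\otimes1_{W_m}\bigr).$$
In the second summand we use a fixed identification $E_{m-1}\cong\mathbb C^{r_{m-1}}$. Let $B=\varinjlim B_m$. This is a unital separable AH algebra.

If $0\ne b\in B_k$, then $b(y^{(m)})\ne0$ for some $m>k$. The image of $b$ in $B_m$ is then nowhere zero, hence full. So $B$ is simple.

For $b\in B_{m-1}$, each normalized fibre trace of $\phi_m(b)$ is within $2\|b\|/(1+\dim W_m)$ of $\operatorname{tr}b(y^{(m)})$. Every tracial state of $B_m$ is an average of fibre traces, and $\dim W_m\to\infty$. So $B$ has exactly one tracial state.

For $b\in B_k$ and $z\in Z$, the values at $z$ of the successive images of $b$ define a block-diagonal operator on $E_\infty$. By continuity, each $b\in B$ defines a norm-continuous equivariant function $z\mapsto b(z)\in B(E_\infty)$. Evaluation at $z$ is a representation of $B$. We use the same notation for matrices over $B$.

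## 7. Proof of Theorem A

Suppose that $A$ is monomial and Morita equivalent to $B$. We construct a map forbidden by (∗).

### Step 1. A monomial hereditary subalgebra of $M_k(B)$

Choose a nonzero monomial element $x\in A$, and put $a=x^*x$, a diagonal operator. The algebra $\overline{aAa}$ is σ-unital and Morita equivalent to $B$. By [BGR], we may identify it with a hereditary subalgebra of $B\otimes\mathcal K$.

Fix $0<\varepsilon<\|a\|$. For large $k$, the unit $1_k$ of $M_k(B)$ satisfies $\|a-a^{1/2}1_ka^{1/2}\|<\varepsilon$. By [KR, Lemma 2.2], there is $d$ with $(a-\varepsilon)_+=d^*a^{1/2}1_ka^{1/2}d$. Put $y=1_ka^{1/2}d$. Then $y^*y=(a-\varepsilon)_+$ and $yy^*\in M_k(B)$.

The hereditary subalgebras generated by $y^*y$ and $yy^*$ are isomorphic. The first is monomial, because it is the closed span of the elements $(a-\varepsilon)_+x'(a-\varepsilon)_+$ with $x'\in A$ monomial. We have obtained a nonzero monomial hereditary subalgebra $H\subset M_k(B)$.

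### Step 2. Choice of a stage and of finitely many elements

Write $q_i$ for the projection onto $E_i$, and also for its matrix amplifications. We claim that there is $m\ge k$ such that, for every $z\in Z$, some $x\in H$ satisfies
$$(q_m-q_{m-1})\,x(z)\,q_{m-1}\ne0.\tag{1}$$

Choose positive elements $h\in H$ and $h'\in M_k(B_{m_0})$ of norm one with $\|h-h'\|<1/10$. By density of the evaluation points, for all large $m$ the image of $h'$ in $M_k(B_{m-1})$ has norm greater than $9/10$ in every fibre. Fix such an $m\ge k$.

For each $z$, the operator $h'(z)$ then has unit eigenvectors $\xi\in\operatorname{ran}q_{m-1}$ and $\eta\in\operatorname{ran}(q_m-q_{m-1})$, with eigenvalues greater than $9/10$. Choose a contraction $b\in M_k(B_m)$ with $b(z)\xi=\eta$. Then $hbh\in H$, and
$$|\langle (hbh)(z)\xi,\eta\rangle|>0.81-0.2>0.$$
This proves the claim.

Monomial elements span a dense subspace of $H$, and $Z$ is compact. We can therefore choose monomial elements $x_1,\dots,x_l\in H$ such that, at every $z$, at least one of them satisfies (1). They generate an exact C\*-algebra, since $M_k(B)$ is nuclear.

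Regard them as elements of $M_m(B)$. Abbreviate $\kappa_m,p_m,V_m,W_m$ to $\kappa,p,V,W$. The amplified projection $q_{m-1}$ now has rank $\kappa$, and $q_m-q_{m-1}$ has range $\mathbb C^\kappa\otimes W$. On that range define
$$c_s(z)=(q_m-q_{m-1})\,x_s(z)\,q_{m-1}\,x_s(z)^*\,(q_m-q_{m-1}).$$
These operators are positive, have rank at most $\kappa$, and never all vanish.

### Step 3. The test maps

Put $j=\max(l,m)$. For $i\ge m$, let
$$x^{(i)}(z)=(q_ix_s(z)q_i)_{s\le l}\in\operatorname{End}(\mathbb C^m\otimes E_i)^l.$$
Define maps $\theta_i:Z\to R_{m,i}$ and $\theta':Z\to R'_m$ as follows.

- For $i>j$, pad $x^{(i)}(z)$ with zeros to an $i$-tuple, and let $\theta_i(z)$ be its component in $R_{m,i}$.
- For $m\le i\le j$, let $\theta_i(z)$ be the component of $\Theta(x^{(i)}(z))$ in $R_{m,i}$.
- Let $\theta'(z)$ be the component of $\sum_sc_s(z)\otimes c_s(z)$ in $R'_m$.

These maps are continuous and equivariant for the compact group
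$$\Gamma_{m,\infty}=\Gamma_m\times\prod_{i>m}C_{m,i}.$$
Their common zero set $Y$ is compact and invariant.

Let $z\in Y$. For $i>j$, the tuple $x^{(i)}(z)$ is $T_i$-fixed, so it commutes with $q_{i-1}$. By induction on $i$ it commutes with $q_j$. Passing to the strong limit, every $x_s(z)$ commutes with $q_j$. Compression by $q_j$ thus gives a finite-dimensional representation of $C^*(x_1,\dots,x_l)$. By Proposition 4.1, $x^{(j)}(z)$ is tame.

On $\mathbb C^m\otimes E_i$, the circle $T_i$ acts as $T_{q_{i-1}}$. We can therefore apply Proposition 3.3(i) for $i=j,j-1,\dots,m+1$, and conclude that $x^{(m)}(z)$ is tame. Proposition 3.3(ii), applied for $i=m$, shows that the $c_s(z)$ commute.

Finally, $\theta'(z)=0$ says that the Weyl unitaries fix $\sum_sc_s(z)\otimes c_s(z)$. This tensor determines the span of the $c_s(z)$, which is the range of the positive operator $t\mapsto\sum_s\operatorname{Tr}(c_s(z)t)\,c_s(z)$ on the Hilbert–Schmidt space. So that span is invariant under conjugation by the Weyl unitaries.

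Let $\mathfrak c(z)$ be the algebra generated by the $c_s(z)$, without adjoining an identity. We have shown that, for $z\in Y$, it is a nonzero commutative \*-algebra invariant under the Weyl unitaries. Each of its minimal projections lies under the support of some $c_s(z)$, and so has rank at most $\kappa$.

### Step 4. Selecting Lagrangians

For $z\in Y$, the group $V$ permutes the minimal projections of $\mathfrak c(z)$, acting by conjugation by $1\otimes w(v)$. Let $\mathcal L(z)$ be the set of their stabilizers.

*Each stabilizer is Lagrangian, and $1\le|\mathcal L(z)|\le\kappa$.* Suppose $v$ and $v'$ stabilize a minimal projection $f$. Taking determinants of the Weyl commutation relation on the range of $f$ gives
$$\zeta^{\omega(v,v')\operatorname{rank}f}=1.$$
Since $\operatorname{rank}f<p$, it follows that $\omega(v,v')=0$. So the stabilizer is isotropic, and the orbit of $f$ has at least $p^\kappa$ elements.

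There are at most $\kappa p^\kappa<p^{\kappa+1}$ minimal projections. Each orbit therefore has exactly $p^\kappa$ elements, and there are at most $\kappa$ orbits. Stabilizers are constant on orbits because $V$ is abelian. This proves the assertion.

*For each Lagrangian $L$, the set $\{z\in Y:L\in\mathcal L(z)\}$ is open in $Y$.* Let $L$ be the stabilizer of a minimal projection $f\in\mathfrak c(z)$. Write $f$ as a real polynomial without constant term in the $c_s(z)$. For $z'\in Y$ near $z$, evaluate the same polynomial at the $c_s(z')$ and apply functional calculus. This gives a projection $f'\in\mathfrak c(z')$ with $\|f'-f\|<1/4$.

For $v\in L$, the conjugate of $f'$ by $1\otimes w(v)$ commutes with $f'$ and is within $1/2$ of it, so it equals $f'$. Thus the $p$-group $L$ permutes the minimal projections of $\mathfrak c(z')$ below $f'$. There are at most $\operatorname{rank}f'=\operatorname{rank}f<p$ of them, so $L$ fixes each one. Their stabilizers are Lagrangians containing $L$, and hence equal $L$. So $L\in\mathcal L(z')$.

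By construction, $z\mapsto\mathcal L(z)$ is $\Gamma_{m,\infty}$-equivariant.

### Step 5. The contradiction

Choose a compatible $\Gamma_{m,\infty}$-invariant metric on $Z$ bounded by $1$, and set $\operatorname{dist}(z,\varnothing)=2$. For each Lagrangian $L$, the set $Y_L=\{z\in Y:L\notin\mathcal L(z)\}$ is closed. Define
$$u_L(z)=\operatorname{dist}(z,Y_L)-\operatorname{dist}(z,Y)\ge0.$$
The map $u=(u_L)_L$ is continuous and equivariant.

At most $\kappa$ coordinates of $u(z)$ are nonzero. This is clear if $Y$ is empty. Otherwise, choose a point $y\in Y$ nearest to $z$; then $u_L(z)=0$ for every $L\notin\mathcal L(y)$. Thus $u$ takes values in the cone over $\Delta_m$. Moreover, $u(z)\ne0$ for $z\in Y$.

The maps $u,\theta',\theta_m,\theta_{m+1},\dots$ therefore have no common zero on $Z$. By compactness, there is $n\ge m$ such that $u$ and $\theta=(\theta',\theta_m,\dots,\theta_n)$ have no common zero. Hence
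$$z\longmapsto\frac{(u(z),\theta(z))}{\|u(z)\|_1+\|\theta(z)\|}$$
is a continuous equivariant map from $Z$ to the join $K_{m,n}$.

Fix the coordinates $z_i$ for $i<m$ and for $i>n$. This gives a $\Gamma_{m,n}$-map $Z_m\times\dots\times Z_n\to K_{m,n}$, contradicting (∗). Theorem A follows. ∎
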